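\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand*{\Qp}{\mathbf{Q}_p}
\newcommand*{\Cp}{\mathbf{C}_p}
\newcommand*{\Zp}{\mathbf{Z}_p}
\newcommand*{\ZZ}{\mathbf{Z}}
\newcommand*{\OO}{\mathcal{O}}
\newcommand*{\Qpbar}{\overline{\mathbf{Q}}_p}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand*{\phiq}{\varphi_q}
\newcommand*{\psiq}{\psi_q}
\newcommand*{\Gal}{\mathrm{Gal}}
\newcommand*{\cor}{\mathrm{cor}}
\newcommand*{\res}{\mathrm{res}}
\newcommand*{\loc}{\mathrm{loc}}
\newcommand*{\cl}{\mathrm{cl}}
\newcommand*{\ev}{\mathrm{ev}}
\newcommand*{\Exp}{\mathrm{Exp}}
\newcommand*{\Mat}{\mathrm{Mat}}
\newcommand*{\Fil}{\mathrm{Fil}}
\newcommand*{\Tr}{\mathrm{Tr}}
\newcommand*{\Nm}{\mathrm{N}}
\newcommand*{\LT}{\mathrm{LT}}
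\newcommand*{\cyc}{\mathrm{cyc}}
\newcommand*{\cH}{\mathrm{H}}
\newcommand*{\chicyc}{\chi_{\cyc}}
\newcommand*{\chilt}{\chi_\pi}
\newcommand*{\afont}{\mathbf{A}}
\newcommand*{\bfont}{\mathbf{B}}
\newcommand*{\atplus}{\widetilde{\mathbf{A}}^+}
\newcommand*{\bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand*{\ddr}{\mathrm{D}_{\mathrm{dR}}}
\newcommand*{\drig}{\mathrm{D}^{\dagger}_{\mathrm{rig}}}
\newcommand*{\calC}{\mathcal{C}}
\newcommand*{\calD}{\mathcal{D}}
\newcommand*{\calU}{\mathcal{U}}
\newcommand*{\calW}{\mathcal{W}}
\newcommand*{\calX}{\mathcal{X}}
\newcommand*{\calY}{\mathcal{Y}}
\newcommand*{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\title[Lubin-Tate Iwasawa theory for arbitrary representations]
{Lubin-Tate Iwasawa theory for arbitrary $p$-adic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\NumberTheoremsIn{subsection}

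\begin{document}

\begin{abstract}
Berger and Fourquaux constructed classes in the cohomology of an $F$-analytic representation along a Lubin-Tate tower, and computed them in the crystalline case. We remove the analyticity assumption. For an arbitrary representation, we describe all corestriction-compatible families up to a finite dimensional space, and we prove the explicit formulas for all de Rham representations. This gives a Perrin-Riou exponential in $[F:\Qp]$ variables around every sufficiently ramified character. If $F \neq \Qp$, we show that its domain is optimal up to a constant, so that no such map exists on the whole weight space.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $F$ be a Galois extension of $\Qp$ of finite degree $d$, with uniformizer $\pi$, ramification index $e$ and residue field $k_F$ of order $q$. Let $F_\infty = \cup_n F_n$ be the Lubin-Tate tower attached to $\pi$, let $\Gamma = \Gal(F_\infty/F)$ and $\Gamma_n=\Gal(F_\infty/F_n)$, and let $\chilt : \Gamma \to \OO_F^\times$ be the Lubin-Tate character. This article is about the groups $\cH^1(F_n,V)$, where $V$ is an arbitrary $F$-linear representation of $G_F$. By Shapiro's lemma, this includes the case of representations of $G_K$ for $K/F$ finite.

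Let $\Sigma = \Gal(F/\Qp)$ and let $V^\tau = F \otimes_{\tau,F} V$ for $\tau \in \Sigma$. One calls $V$ \emph{$F$-analytic} if $\Cp \otimes_F V^\tau$ is trivial for each $\tau \neq 1$. When $d>1$ this is a strong restriction, which already excludes the cyclotomic character. By \cite{Ber16}, an $F$-analytic $V$ has a Lubin-Tate $(\phi,\Gamma)$-module $\drig(V)$ over the Robba ring. Our starting point is the main result of \cite{BF17}.

\begin{enonce*}{Theorem}
If $V$ is $F$-analytic, there are corestriction-compatible maps $h^1_{F_n,V} : \drig(V)^{\psiq=1} \to \cH^1(F_n,V)$. If $V$ is also crystalline, they give rise to a big exponential map, which interpolates the Bloch-Kato exponentials and dual exponentials of the $V(\chilt^j)$.
\end{enonce*}

The big exponential depends on one variable, although $\Gamma$ has dimension $d$. Berger and Fourquaux ask whether their constructions extend to the twists of $V$ by arbitrary representations of $\Gamma$. We extend them to \emph{all} representations of $G_F$, at the cost of finitely many layers of the tower.

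The module $\drig(V)$ does not exist in general, and it is not the right source even for those twists (remark \ref{literal}). We replace it by a local object. Let $\bfont_r^+$ be the ring of functions on the disk of radius $|\pi|^r$ around the de Rham point of the Fargues-Fontaine curve. Let $N_n(V)$ be the space of vectors of $\bfont_r^+ \otimes_F V$ on which $G_{F_n}$ acts $F$-analytically through $\Gamma_n$, and let $R_n^+=N_n(F)$. The ring $R_n^+$ is an affinoid algebra in one variable, which contains the period $t$ of $\chilt$. We have the derivative $\nabla$ of the action of $\Gamma$ on $N_n(V)$ and, for large $n$, a normalized trace $\psi : N_n(V) \to N_{n-1}(V)$. Let $\cH^1(F_n,V)^{\cor=0}$ be the kernel of $\cor_{F_n/F_{n-1}}$. Our first result combines theorems \ref{frame}, \ref{decomp} and \ref{compare}.

\begin{enonce*}{Theorem A}
Let $V$ be any representation of $G_F$. If $r \gg 0$, and $n$ is large enough in terms of $V$ and $r$, then $N_n(V)$ is free of rank $\dim V$ over $R_n^+$, and there is a natural $\Gamma$-equivariant map
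\[ \cl_{n,V} : N_n(V)^{\psi=0} \to \cH^1(F_n,V)^{\cor=0} \]
with the following properties.
\begin{enumerate}
\item The maps $\cl_{n,V^\tau}$ induce an isomorphism
\[ \bigoplus_{\tau \in \Sigma} N_n(V^\tau)^{\psi=0}/\nabla \simeq \cH^1(F_n,V)^{\cor=0}. \]
\item If $V$ is $F$-analytic and $y \in \drig(V)^{\psiq=1}$, then
\[ h^1_{F_n,V}(y) - q^{-1} \res\, h^1_{F_{n-1},V}(y) = \cl_{n,V}(\phiq^{-n}(1-\phiq)y). \]
\end{enumerate}
\end{enonce*}

A corestriction-compatible family $\{c_n\}$ amounts to one term $c_{n_0}$, together with the classes $c_n - q^{-1} \res(c_{n-1}) \in \cH^1(F_n,V)^{\cor=0}$ for $n>n_0$, which are arbitrary. Theorem A therefore describes all such families up to a finite dimensional space. Those of \cite{BF17} lie in one of the $d$ summands.

The definition of the map is $\cl_{n,V}(y) = q^{-n} \exp(\nabla^{-1} y)$. Here $\nabla^{-1} y$ only exists on the boundary of the disk, and $\exp$ is an extension of Bloch-Kato's exponential \cite{BK90} to principal parts with an essential singularity.

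We say that $V$ is \emph{de Rham at the identity} if $\ddr(V) = (\bdr \otimes_F V)^{G_F}$ has dimension $\dim V$. This holds for all de Rham representations. In this case $N_n(V) \subset F_n \dpar{t} \otimes_F \ddr(V)$, and we write $[y]_0$ for the coefficient of $t^0$ in $y$. Take $h \geq 1$ with $\Fil^{-h} \ddr(V) = \ddr(V)$ and put $\nabla_i = \nabla-i$. The next result (theorem \ref{explicit}) extends theorems B and C of \cite{BF17}.

\begin{enonce*}{Theorem B}
If $V$ is de Rham at the identity and $r$, $n$ are as in theorem A, then
\begin{align*}
\exp^*(\cl_{n,V}(y)) &= q^{-n} [y]_0 && \text{for $y \in N_n(V)^{\psi=0}$,} \\
\cl_{n,V}(\nabla_{h-1} \cdots \nabla_0\, y) &= (-1)^{h-1}(h-1)! \exp(q^{-n}[y]_0) && \text{for $y \in (R_n^+)^{\psi=0} \otimes_F \ddr(V)$.}
\end{align*}
\end{enonce*}

These constructions work in families. Let $A$ be an affinoid $F$-algebra. We say that a continuous character $\delta : \Gamma \to A^\times$ has \emph{level} $m$ if $\|\delta(g)-1\| \leq |2p|$ for all $g \in \Gamma_m$. Its weights $w_\tau \in A$ are defined by $\log \delta = \sum_\tau w_\tau \cdot \tau(\log \chilt)$. We attach to $\delta$ a free $R_n^+ \hot A$-module $N_n(\delta)$ of rank one, with a connection $\partial$ that is bijective on $N_n(\delta)^{\psi=0}$. We then prove the following (theorem \ref{bigexp}).

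\begin{enonce*}{Theorem C}
Let $V$ be de Rham at the identity and let $r \gg 0$. There is a constant $c$ such that for every $\delta$ of level $m$ and every $n \geq m+c$, we have an $A[\Gamma]$-linear map
\[ \Exp_{V,h} : N_n(\delta)^{\psi=0} \otimes_F \ddr(V) \to \cH^1(F_n, V \otimes_F A(\delta)) \]
with the following property. If $x \in \mathrm{Sp}(A)$ is such that $j = w_1(x)$ is an integer, and if $\ev_x(f) = q^{-n} [t^{-j} \partial^{-j} f_x]_0$, then
\begin{align*}
\Exp_{V,h}(f)_x &= (-1)^{h+j-1} (h+j-1)! \exp(\ev_x(f)) && \text{if $h+j \geq 1$,} \\
\exp^*(\Exp_{V,h}(f)_x) &= \ev_x(f)/(-h-j)! && \text{if $h+j \leq 0$.}
\end{align*}
\end{enonce*}

No condition is imposed on the other $d-1$ weights. The characters of level $m$ form an affinoid group $\calW_m$ of dimension $d$, and these groups exhaust the weight space of $\Gamma$. If $\eta$ is a finite order character of conductor $n$, theorem C interpolates the exponentials over $\eta \cdot \calW_{n-c}$. It is natural to hope for one map over the whole weight space, as in Perrin-Riou's theory \cite{PR94}. Our last result (theorem \ref{nogo}) shows that this is impossible, even for $V=F$, and that $n-c$ cannot be replaced by $n$.

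\begin{enonce*}{Theorem D}
Assume that $F \neq \Qp$ and $m \gg 0$. Let $A$ be the ring of functions on the neutral component of $\calW_m$, with universal character $\delta$, and let $z \in \cH^1(F,A(\delta))$. If $z_x \in \exp(\ddr(\delta_x))$ for every locally algebraic $x$ of conductor $>m-2e$ whose weights are large enough, then $z$ is $A$-torsion.
\end{enonce*}

We do not determine the best constant $c$. Nor do we know whether the condition on the conductor can be dropped for a non-analytic crystalline $V$ if one only twists by $F$-analytic characters.

The closest earlier results are the following. Schneider and Venjakob \cite{SV17} describe the integral Iwasawa cohomology of any representation by its \'etale $(\phi,\Gamma)$-module. The reciprocity laws of \cite{SV23} and \cite{SaV24} assume that $V$ or $V^*(1)$ is crystalline and $F$-analytic, and \cite{MSVW} deals with $F$-analytic $(\phi,\Gamma)$-modules. For $F$-analytic $V$, M.~Schneider and Steingart \cite{SS26} prove that $\drig(V)^{\psiq=1}/\nabla$ has finite codimension in the space of compatible families of $F$-analytic classes. This corresponds to the summand $\tau=1$ of theorem A.

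In the cyclotomic case, de Rham representations are treated by Nakamura \cite{Nak14} and Rodrigues Jacinto \cite{RJ18}. The idea of interpolating only near very ramified characters comes from \cite{RJ18}, and from the $p$-adic $L$-functions of Andreatta and Iovita at non-split primes \cite{AI24}. Theorem D is in the spirit of Rubin's observation \cite{Rub87} that anticyclotomic local points depend on the parity of the conductor. Finally, the ring $\cup_r \bfont_r^+$ and its representations are studied in \cite{Wie23} and \cite{GW26}. For our purposes it is essential to keep $r$ fixed while $n$ grows.

\section{Representations near the de Rham point}

This chapter shows that every representation becomes $F$-analytic on a small disk, with a uniform estimate for its twists by characters of $\Gamma$.

\subsection{Notation}
\label{nota}

Let $H_F = \Gal(\Qpbar/F_\infty)$, $d_n = [F_n:F]$ and $\ell(g) = \log \chilt(g)$. For $n>e$, the map $\ell$ identifies $\Gamma_n$ with $\pi^n \OO_F$. Unadorned tensor products are over $F$. A representation with coefficients in a finite extension of $F$ is regarded as an $F$-linear one. A character of $\Gamma$ is locally algebraic if it is of the form $\eta \prod_\tau (\tau \chilt)^{k_\tau}$ with $\eta$ of finite order and $k_\tau \in \ZZ$. Its conductor is the least $n$ such that $\eta(\Gamma_n)=1$.

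We use the coordinate on the Lubin-Tate group $\LT$ for which $[\pi](T) = T^q+\pi T$. Let $\atplus = \OO_F \otimes_{W(k_F)} W(\OO_{\Cp}^\flat)$, with its Frobenius $\phiq$ and its map $\theta$ onto $\OO_{\Cp}$. By \S 9.2 of \cite{Col02}, there are elements $T_n \in \atplus$ such that $T_n = \phiq(T_{n+1}) = [\pi](T_{n+1})$ and $g(T_n) = [\chilt(g)](T_n)$, and such that $u_n = \theta(T_n)$ is a torsion point of exact order $\pi^n$. The ideal $\ker \theta$ is generated by $\xi = T_1^{q-1}+\pi$, and also by $[\pi^\flat]-\pi$. We put $t = \log_{\LT}(T_0) = \pi^n \log_{\LT}(T_n)$.

Let $M$ be a Banach representation of $G_F$ and take $n>e$. We say that $x \in M$ is \emph{$n$-analytic} if there are $x_k \in M$ with $\pi^{nk} x_k \to 0$ and $g(x) = \sum_{k \geq 0} \ell(g)^k x_k$ for all $g \in G_{F_n}$. We then put $\nabla x = x_1$. The $n$-analytic vectors are stable under $G_F$ and $\nabla$, these commute, and $x_k = \nabla^k x/k!$. The locally $F$-analytic vectors of $\widehat{F}_\infty$ are the elements of $F_\infty$ (see \cite{BC16}, or the end of \S 2 of \cite{Ber16}). Hence the $n$-analytic vectors of $\Cp$ are the elements of $F_n$.

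\subsection{Functions on a disk}
\label{disk}

Let $\calY = \mathrm{Spa}(\atplus) \setminus \{\pi [\pi^\flat]=0\}$ and let $\calX = \calY/\phiq^{\ZZ}$ be the Fargues-Fontaine curve. We use the following facts (\cite{FF18} and \S II.2 of \cite{FS21}): $\cH^0(\calX,\OO)=F$, $\cH^1(\calX,\OO)=0$, and the zeroes of $t$ on $\calY$ are simple and form the $\phiq$-orbit of the point $\xi=0$.

Throughout, $r$ is an integer such that $r \geq e+2$, and such that $|\pi|^r < |\pi-\tau(\pi)|$ whenever $\tau(\pi) \neq \pi$. Let $X = \xi/\pi^r$, and let $\afont_r^+$ and $\afont_r$ be the $\pi$-adic completions of $\atplus[X]$ and $\atplus[X^{\pm 1}]$. They are the unit balls of the Banach algebras $\bfont_r^+ = \afont_r^+[1/\pi]$ and $\bfont_r = \afont_r[1/\pi]$, which are the rings of functions on the disk $\calD = \{|X| \leq 1\} \subset \calY$ and on its boundary $\{|X|=1\}$. Since $(\pi,\xi)$ is a regular sequence, we have
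\[ \afont_r^+/X = \OO_{\Cp}, \qquad \afont_r^+/\pi = (\OO_{\Cp}/\pi)[X], \qquad \afont_r/\pi = (\OO_{\Cp}/\pi)[X^{\pm 1}]. \]
In particular, $\bfont_r^+$ embeds isometrically in $\bfont_r$, and it injects in its $X$-adic completion $\bdr^+$.

On $\calD$ we have $|[\pi^\flat]| = |\pi|$, so that $\calD$ embeds in $\calX$. If $\tau \in \Sigma$ acts on $k_F$ by $x \mapsto x^{p^j}$ with $1 \leq p^j < q$, let $\tilde{\tau}$ be the $G_F$-equivariant automorphism $\tau \otimes \phi^j$ of $\atplus$. For $\tau \neq 1$, the disks $\calD$ and $\tilde{\tau}(\calD)$ are disjoint in $\calX$. This follows from comparing $|[\pi^\flat]|$ with $|\pi|$ if $j \neq 0$, and from our condition on $r$ if $j=0$. Therefore $t_\tau = \tilde{\tau}(t)$ is a unit of $\bfont_r^+$ for $\tau \neq 1$. It satisfies $g(t_\tau) = \tau(\chilt(g)) t_\tau$.

\begin{lemm}
\label{shrink}
Take $b \in \bfont_r^+$. If $|\theta(b)| \leq |\pi|^k$, then $b \in \pi^k \afont_s^+$ for $s \gg 0$. If $\theta(b) \neq 0$, then $b$ is a unit of $\bfont_s^+$ for $s \gg 0$. Each finite extension of $F$ inside $\bdr^+$ lies in $\bfont_s^+$ for $s \gg 0$.
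\end{lemm}

\begin{proof}
Write $b = \pi^k b_0 + \xi b_1$ with $b_0 \in \atplus$ and $b_1 \in \bfont_r^+$. Since $\xi \in \pi^s \afont_s^+$, we get the first claim. The second one follows from the first, applied to $bb'-1$ where $\theta(bb')=1$. Finally, let $P$ be the minimal polynomial of an element of $\OO_{\Qpbar}$ and let $b \in \atplus$ lift that element. As $s$ grows, $P(b)$ tends to $0$ while $P'(b)^{-1}$ stays bounded, so that Newton's method applies.
\end{proof}

For $n \geq 1$, let $R_n^+ \subset \bfont_r^+$ and $R_n \subset \bfont_r$ be the closures of $F[T_n,X]$ and $F[T_n,X^{\pm 1}]$. The element $\xi$ is an Eisenstein polynomial of degree $d_n$ in $T_n$. By reducing modulo $\pi$, we see that the $T_n^i X^k$ with $0 \leq i < d_n$ and $k \in \ZZ$ form an orthonormal basis of $R_n$, and that those with $k \geq 0$ form one of $R_n^+$. Likewise, the $T_n^i$ with $0 \leq i<q^{n-m}$ form a basis of $R_n^+$ over $R_m^+$ and of $R_n$ over $R_m$.

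We have $T_0 = \pi^r T_1 X$, $T_1^{q-1} = -\pi(1-\pi^{r-1}X)$ and $t = T_0 \prod_{k \geq 0} (1+[\pi^k](T_0)^{q-1}/\pi)$. Hence $t/X$ is a unit of $R_1^+$, and
\begin{equation}
\label{normt}
\|t/X\| \leq |\pi|^r, \qquad \|X/t\| \leq |\pi|^{-r-1}.
\end{equation}
The $t$-adic completion of $R_n^+$ is the subring $F_n \dcroc{t}$ of $\bdr^+$. The next lemma is a variant for disks of the computations of \S\S 3--4 of \cite{Ber16}.

\begin{lemm}
\label{anvec}
Assume that $n>r$.
\begin{enumerate}
\item The derivation $\partial = d/dt$ acts on $R_n^+$ and $R_n$, with norm $\leq |\pi|^{-n}$. The elements of $R_n$ are $n$-analytic, and $\nabla = t \partial$ on $R_n$.
\item We have $\bfont_r^+ \cap F_n \dcroc{t} = R_n^+$.
\item The spaces of $n$-analytic vectors of $\bfont_r^+$ and of $\bfont_r^+/t^k$ are $R_n^+$ and $R_n^+/t^k$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $\partial T_n = \pi^{-n} \log_{\LT}'(T_n)^{-1} \in \pi^{-n} \OO_F \dcroc{T_n}$ and $\partial X \in \pi^{-r-1} \OO_F \dcroc{T_1}$, which gives the bound on $\partial$. If $g \in \Gamma_n$, then $\|\ell(g) t \partial\| \leq |\pi|^r < |p|$, so that $\exp(\ell(g) t \partial)$ is a continuous automorphism of $R_n$. It agrees with $g$ on each $R_n^+/t^k = F_n[t]/t^k$, hence on $R_n^+$, and hence on $R_n$ by density of $R_n^+[1/t]$. This proves (1).

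Let $S = \afont_r^+ \cap F_n \dcroc{t}$. Since $\theta(S) = \OO_{F_n}$, we have $S = \OO_F[T_n]+XS$, and so $S = \OO_F[T_n,X] + X^k S$ for all $k$. The image of an element of $S$ in $(\OO_{\Cp}/\pi)[X]$ is therefore a polynomial with coefficients in $\OO_{F_n}/\pi$. It follows that $S = \OO_F[T_n,X]+\pi S$, which implies (2).

If $b \in \bfont_r^+/t^k$ is $n$-analytic, then $\theta(b) \in F_n$. We can write $b = b_0+tb'$ with $b_0 \in R_n^+$, and $b' \in \bfont_r^+/t^{k-1}$ is again $n$-analytic. By induction, $b \in R_n^+/t^k$. The case of $\bfont_r^+$ follows from this and (2).
\end{proof}

\subsection{$F$-analytic frames}

Let $A$ be a Banach $F$-algebra, on which $G_F$ acts trivially. Let $W$ be a finite free $A$-module with a continuous $A$-linear action of $G_F$.

\begin{defi}
\label{defframe}
A \emph{frame of level $m>r$} of $W$ is a basis $v=(v_i)$ of $\bfont_r^+ \hot W$ over $\bfont_r^+ \hot A$, consisting of $m$-analytic vectors, such that $\Mat(g)$ has entries in $R_m^+ \hot A$ for all $g \in G_F$ and such that $\|\Mat(\nabla)\| \leq |\pi|^{r-m}$. For $n \geq m$, we then put
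\[ N_n(W) = \oplus_i (R_n^+ \hot A) v_i, \qquad M_n(W) = \oplus_i (R_n \hot A) v_i \subset \bfont_r \hot W. \]
\end{defi}

We give these modules the sup norm. They are stable under $\Gamma$ and $\nabla$, their elements are $n$-analytic, and by lemma \ref{anvec} we have
\begin{equation}
\label{normnabla}
\|\nabla\| \leq |\pi|^{r-n} \quad \text{on $M_n(W)$.}
\end{equation}
A frame of level $m$ is a frame of every higher level. Frames are compatible with tensor products and with norm-decreasing base changes $A \to A'$. A frame over a finite extension $E$ of $F$ gives a frame over $F$ of the same level, by choosing a basis of $\OO_E$.

\begin{lemm}
\label{intrinsic}
Let $V$ be a representation of $G_F$. A basis of $\bfont_r^+ \otimes V$ whose elements are $m$-analytic for some $m$ is a frame of some level. If $V$ has a frame of level $m$ and $n \geq m$, then $N_n(V)$ and $N_n(V)/t^k$ are the spaces of $n$-analytic vectors of $\bfont_r^+ \otimes V$ and $(\bfont_r^+/t^k) \otimes V$.
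\end{lemm}

\begin{proof}
In such a basis, $\Mat(g) = U(\ell(g))$ on $G_{F_m}$ for a power series $U$. We have $U(\pi^n Y) \equiv 1 \bmod \pi$ for $n \gg 0$, and for all $n \geq m$ in the case of a frame of level $m$. For such an $n$, the series $U(\pi^n Y)^{-1}$ converges on the closed unit disk. A vector is then $n$-analytic if and only if its coordinates are, and lemma \ref{anvec} gives the second claim. Applying this to the vectors $g(v_i)$ shows that $\Mat(g)$ has entries in $R_n^+$. Since $\|\Mat(\nabla)\| \leq |\pi|^{r-n}$ for $n \gg 0$, we get the first claim.
\end{proof}

The proof of the following theorem is a change of variable, in the spirit of \cite{BC16} and of the monodromy theorem of \cite{Ber16}.

\begin{theo}
\label{frame}
Every representation $V$ of $G_F$ has a frame, for all $r \gg 0$.
\end{theo}

\begin{proof}
The cyclotomic $(\phi,\Gamma)$-module of the $\Qp$-linear representation underlying $V$ is overconvergent \cite{CC98}. After applying a large power of $\phi^{-1}$, a basis of it is defined on the circle $|[p^\flat]|=|p|$, which contains $\calD$, and consists of locally analytic vectors (\S 8 of \cite{Ber16}). We obtain finitely many $x \in \bfont_r^+ \otimes V$ whose images span $\Cp \otimes V$. For each of them, there is a series $P_x(Y)$ with coefficients in $\bfont_r^+ \otimes V$ and positive radius of convergence, such that $g(x) = P_x(\log \chicyc(g))$ for $g$ in an open subgroup of $G_F$. Computing $gg'(x)$ in two ways gives $(gP_x)(Y) = P_x(Y+\log \chicyc(g))$.

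Let $t_{\cyc}$ be the period of $\chicyc$. The element $u = t_{\cyc}/t$ of $\bfont_r^+$ satisfies $\theta(u) \neq 0$. Choose $a \in \Qpbar$ close to $\theta(u)$. By lemma \ref{shrink}, after increasing $r$ we can assume that $z = \log(u/a)$ is as small as we like in $\bfont_r^+$. On an open subgroup of $G_F$ we have $g(z) = z + \log \chicyc(g) - \ell(g)$. The vectors $x' = P_x(-z)$ are close to the $x$, so that their images still span $\Cp \otimes V$. They satisfy
\[ g(x') = P_x(-z+\ell(g)) \]
for all $g \in G_L$, where $L/F$ is a suitable finite Galois extension.

Increase $r$ so that $L \subset \bfont_r^+$, and consider the vectors $\sum_{\sigma \in H_F/(H_F \cap G_L)} \sigma(\lambda x')$ with $\lambda \in L$. They are $m$-analytic for $m \gg 0$, and their images span $\Cp \otimes V$ by linear independence of characters. Choose $\dim V$ of them whose images form a basis. By lemma \ref{shrink}, they form a basis of $\bfont_r^+ \otimes V$ for all large $r$, and we conclude by lemma \ref{intrinsic}.
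\end{proof}

\subsection{Families of characters}

We now fix $r$, and bound the level of a frame of $A(\delta)$ in terms of the level of $\delta$.

\begin{prop}
\label{charframe}
There is a constant $c_0$, depending only on $F$, $\pi$ and $r$, with the following property. If $\delta : \Gamma \to A^\times$ has level $m$, then $A(\delta)$ has a frame $v$ of level $k=m+c_0$ such that $\nabla v = (w_1+t\beta) v$, with $\beta \in R_k^+ \hot A$ and $\|\beta\| \leq |\pi|^{-k}$.
\end{prop}

\begin{proof}
The letter $C$ denotes constants that depend only on $F$, $\pi$ and $r$. Since $\log \delta$ is bounded by $1$ on $\Gamma_m$, we have $\|w_\tau\| \leq C|\pi|^{-m}$.

Take $\tau \neq 1$ and $j$ as in \S \ref{disk}, and let $\log_{\LT}^\tau$ be obtained by applying $\tau$ to the coefficients of $\log_{\LT}$. We compare
\[ t_\tau = \tau(\pi)^k \log_{\LT}^\tau(\tilde{\tau}(T_k)) \quad\text{with}\quad t_{\tau,k} = \tau(\pi)^k \log_{\LT}^\tau(T_k^{p^j}) \in R_k^+. \]
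We have $\tilde{\tau}(T_k) \equiv T_k^{p^j} \bmod \pi$, and $\log_{\LT}'$ has integral coefficients. Taylor's formula therefore gives $\|t_\tau-t_{\tau,k}\| \leq C|\pi|^k$, and the formula for $\partial T_k$ gives $\|\partial t_{\tau,k}\| \leq 1$. If $c_0$ is large, $t_{\tau,k}$ is a unit of $\bfont_r^+$ whose inverse has norm $\leq C$. It is then a unit of $R_k^+$ by lemma \ref{anvec}. Moreover $\lambda_\tau = \log(t_{\tau,k}/t_\tau)$ has norm $\leq C|\pi|^k$.

Let $v_\delta$ be the basis of $A(\delta)$. If $c_0$ is large, the vector $v = \exp(\sum_{\tau \neq 1} w_\tau \lambda_\tau) v_\delta$ is well defined. For all $g \in G_F$, we have
\[ g(\lambda_\tau) - \lambda_\tau = \log \frac{g(t_{\tau,k})}{\tau(\chilt(g))\, t_{\tau,k}} \in R_k^+, \]
so that $g(v) \in (R_k^+ \hot A) v$. If $g \in G_{F_k}$, the terms in $\tau(\ell(g))$ cancel against $\delta(g)$, and
\[ g(v) = \exp \Big( w_1 \ell(g) + \sum_{\tau \neq 1} w_\tau \log \frac{g(t_{\tau,k})}{t_{\tau,k}} \Big) v. \]
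By lemma \ref{anvec}, $g(t_{\tau,k})/t_{\tau,k}-1$ is a power series in $\ell(g)/\pi^k$ of Gauss norm $\leq C|\pi|^k$. Hence $v$ is $k$-analytic, and $\nabla v = (w_1+t\beta)v$ with $\beta = \sum_{\tau \neq 1} w_\tau \partial t_{\tau,k}/t_{\tau,k}$. Both $w_1$ and $\beta$ have norm $\leq C|\pi|^{-m}$, which is $\leq |\pi|^{r-k}$ if $c_0$ is large.
\end{proof}

We write $N_n(\delta)$ for $N_n(A(\delta))$, and we define a connection on it by $\partial(fv) = (\partial f+\beta f)v$. We then have $\nabla = t\partial+w_1$ on $N_n(\delta)$.

\section{Principal parts and Iwasawa theory}

We now define the maps $\cl_{n,V}$ and prove theorem A.

\subsection{The exponential of a principal part}
\label{princ}

Let $\calU \subset \calX$ be the complement of the closed subset $\{|X|<1\}$ of $\calD$. It is a $G_F$-stable quasi-compact open subset, so that $\OO(\calU)$ is a Banach representation of $G_F$. We have $\calX = \calU \cup \calD$ and $\OO(\calU \cap \calD) = \bfont_r$. The Mayer-Vietoris sequence and the facts recalled in \S \ref{disk} give an exact sequence
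\begin{equation}
\label{fund}
0 \to F \to \OO(\calU) \to \bfont_r/\bfont_r^+ \to 0.
\end{equation}
It splits as a sequence of $F$-Banach spaces, and so remains exact after $\hot W$. For $K/F$ finite, we get a connecting map
\[ \exp_{K,W} : ((\bfont_r/\bfont_r^+) \hot W)^{G_K} \to \cH^1(K,W), \]
which is functorial in $W$ and transforms traces into corestrictions.

The module $\bfont_r/\bfont_r^+$ contains $\bfont_r^+[1/t]/\bfont_r^+ = \bdr/\bdr^+$. The pullback of \eqref{fund} to this submodule is the fundamental exact sequence used in \S 3.2 of \cite{BF17}. Hence $\exp_{K,V}$ extends the restriction of Bloch-Kato's exponential to the summand $(\bdr \otimes_F V)^{G_K}$ of $(\bdr \otimes_{\Qp} V)^{G_K}$.

The representations $V$ and $V^\tau$ have the same underlying $\Qp$-linear representation. We let $\loc_\tau$ be the map $\cH^1(K,V) = \cH^1(K,V^\tau) \to \cH^1(K,\bfont_r^+ \otimes V^\tau)$.

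\begin{lemm}
\label{locexp}
Let $\omega \in \bfont_r \otimes V$ be such that its class $\overline{\omega}$ modulo $\bfont_r^+ \otimes V$ is fixed by $G_K$. Then $\loc_1(\exp_{K,V}(\overline{\omega}))$ is the class of $g \mapsto (g-1)\omega$, and $\loc_\tau(\exp_{K,V}(\overline{\omega}))=0$ for $\tau \neq 1$.
\end{lemm}

\begin{proof}
The class $\exp_{K,V}(\overline{\omega})$ is that of $g \mapsto (g-1)\omega'$, where $\omega' \in \OO(\calU) \otimes V$ lifts $\overline{\omega}$. The first claim holds because $\omega'-\omega \in \bfont_r^+ \otimes V$. If $\tau \neq 1$, then $\tilde{\tau}(\calD) \subset \calU$, which gives an equivariant ring homomorphism $\OO(\calU) \to \bfont_r^+$ that extends $\tau$. The map $V \to \bfont_r^+ \otimes V^\tau$ therefore factors through $\OO(\calU) \otimes V$, where our cocycle is a coboundary.
\end{proof}

\subsection{The operator $\nabla^{-1}$}

Let $W$ have a frame of level $m$, and write $N_n$ and $M_n$ for $N_n(W)$ and $M_n(W)$. For $n>m$, let $\psi : M_n \to M_{n-1}$ be given by $q^{-1} \Tr_{R_n/R_{n-1}}$ on each coordinate. It is a projector, so that $N_n = N_{n-1} \oplus N_n^{\psi=0}$.

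\begin{lemm}
\label{psitrace}
We have $q \psi = \sum_{g \in \Gamma_{n-1}/\Gamma_n} g \circ \exp(-\ell(g)\nabla)$ on $M_n$. In particular, $\psi$ commutes with $\Gamma$ and $\nabla$. On $N_n^{\nabla=0}$, on $N_n/\nabla N_n$ and on $(M_n/N_n)^{\nabla=0}$, the group $\Gamma_n$ acts trivially and $q\psi = \sum_{g \in \Gamma_{n-1}/\Gamma_n} g$.
\end{lemm}

\begin{proof}
For $g \in \Gamma_{n-1}$, the exponential converges by \eqref{normnabla}, since $|\pi|^{r-1}<|p|$. The semilinear operator $g \circ \exp(-\ell(g)\nabla)$ fixes the frame, and it acts on $R_n^+ \subset F_n \dcroc{t}$ through the coefficients only. This proves the formula on $N_n[1/t]$, which is dense in $M_n$. The other claims follow, because $\exp(\pm\ell(g)\nabla)-1$ is $\nabla$ times a convergent series in $\nabla$.
\end{proof}

The proof of the next theorem adapts a method of Colmez \cite{Col16}.

\begin{theo}
\label{invert}
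Assume that $n \geq m+r$.
\begin{enumerate}
\item The operator $\nabla$ is bijective on $M_n^{\psi=0}$.
\item If $A=F$, then $N_n^{\psi=0}/\nabla N_n^{\psi=0}$ has dimension $(d_n-d_{n-1}) \dim W$.
\item If $W=A(\delta)$ and the frame is given by proposition \ref{charframe}, then $\partial$ is bijective on $N_n^{\psi=0}$.
\end{enumerate}
\end{theo}

\begin{proof}
Since $\Cp$ has an orthonormal basis over $F$ for an equivalent norm, a map of $F$-Banach spaces is bijective if it becomes so after $\hot \Cp$. The cokernel of a closed embedding also commutes with $\hot \Cp$, and (1) implies that $\nabla$ is a closed embedding on $N_n^{\psi=0}$. We may therefore replace $A$ by $A \hot \Cp$.

By \S 3 of \cite{ST01}, there is $\Omega \in \OO_{\Cp}$ with $|\Omega| \geq |p|$ such that the series $\varepsilon_b(T) = \exp(b \Omega \log_{\LT}(T))$, for $b \in \OO_F$, lie in $1+T\OO_{\Cp} \dcroc{T}$ and identify $\OO_F/\pi^k$ with the character group of $\LT[\pi^k]$. The map $[\pi^{n-m}]$ is a Galois covering of the open unit disk, with group $\LT[\pi^{n-m}]$. Decomposing functions into eigenvectors for this group gives
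\[ N_n^{\psi=0} = \oplus_b\, \varepsilon_b(T_n) N_m, \qquad M_n^{\psi=0} = \oplus_b\, \varepsilon_b(T_n) M_m, \]
where $b$ runs through representatives of $(\OO_F/\pi^{n-m})^\times$.

Put $\alpha = b \Omega \pi^{-n}$, so that $|\alpha|^{-1} \leq |\pi|^{n-e}$. If $x \in M_m$, then
\[ \nabla(\varepsilon_b(T_n) x) = \varepsilon_b(T_n) (\alpha t+\nabla) x. \]
The element $t$ is invertible in $R_m$. By \eqref{normt} and \eqref{normnabla}, the operator $(\alpha t)^{-1} \nabla$ on $M_m$ has norm $\leq |\pi|^{n-m-e-1}<1$. This proves (1).

For (2), let $S \subset N_m$ be the $\Cp$-span of the $T_m^k v_i$ with $0 \leq k<d_m$. The map $N_m \oplus S \to N_m$ given by $(x,s) \mapsto tx+s$ is bijective, and $\|x\| \leq |\pi|^{-r-1} \|tx+s\|$. By the same estimate as above, $(x,s) \mapsto tx+\alpha^{-1}\nabla x+s$ is bijective. Each $b$ thus contributes $d_m \dim W$ to the cokernel of $\nabla$, and there are $(d_n-d_{n-1})/d_m$ values of $b$.

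For (3), the operator $\partial$ acts on the summand indexed by $b$ through the operator $\alpha+\partial$ on $N_m$, where $\|\partial\| \leq |\pi|^{-m} < |\alpha|$.
\end{proof}

\subsection{Construction of the classes}

We still assume that $n \geq m+r$. Take $y \in N_n(W)^{\psi=0}$ and let $\omega = \nabla^{-1} y \in M_n(W)^{\psi=0}$. Its class $\overline{\omega}$ modulo $N_n(W)$ is killed by $\nabla$. By lemma \ref{psitrace}, $\overline{\omega}$ is fixed by $\Gamma_n$ and its trace to $F_{n-1}$ is zero.

\begin{defi}
\label{defcl}
We let $\cl_{n,W}(y) = q^{-n} \exp_{F_n,W}(\overline{\omega}) \in \cH^1(F_n,W)^{\cor=0}$.
\end{defi}

This map is $A[\Gamma]$-linear and commutes with base change. If $A=F$, it is independent of the frame and functorial, by lemmas \ref{intrinsic} and \ref{psitrace}. By lemma \ref{locexp}, the class $\loc_1(\cl_{n,V}(y))$ is then represented by
\begin{equation}
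\label{cocycle}
g \mapsto q^{-n} (g-1)\omega = q^{-n} \sum_{k \geq 1} \frac{\ell(g)^k}{k!} \nabla^{k-1} y.
\end{equation}

\begin{prop}
\label{kernel}
The kernels of $\cl_{n,V}$ and of $\loc_1 \circ \cl_{n,V}$ are both equal to $\nabla N_n(V)^{\psi=0}$.
\end{prop}

\begin{proof}
If $y \in \nabla N_n(V)^{\psi=0}$, then $\overline{\omega}=0$. Conversely, suppose that $(g-1)\omega = (g-1)b$ on $G_{F_n}$, with $b \in \bfont_r^+ \otimes V$. By \eqref{cocycle}, $b$ is $n$-analytic and $\nabla b = y$. Lemma \ref{intrinsic} shows that $b \in N_n(V)$, and then $y = \nabla(b-\psi(b))$.
\end{proof}

\begin{theo}
\label{decomp}
Assume that $V^*(1)$ and all the $V^\tau$ have frames of level $m$. If $n \geq m+r$, the maps $\cl_{n,V^\tau}$ induce an isomorphism of $\Qp[\Gamma]$-modules
\[ \bigoplus_{\tau \in \Sigma} N_n(V^\tau)^{\psi=0}/\nabla \to \cH^1(F_n,V)^{\cor=0}. \]
\end{theo}

\begin{proof}
By lemma \ref{locexp} applied to $V^\sigma$, we have $\loc_\tau \circ \cl_{n,V^\sigma}=0$ for $\tau \neq \sigma$. Together with proposition \ref{kernel}, this shows that the map is injective.

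An element of $V^{G_{F_n}}$ whose trace to $F_{n-1}$ is zero lies in $N_n(V)^{\psi=0}$ and is killed by $\nabla$, so it is zero. Hence $\cH^0(F_n,V) = \cH^0(F_{n-1},V)$, and the same holds for $V^*(1)$. Tate's duality and Euler characteristic formula, and the surjectivity of $\cor$, now give
\[ \dim_F \cH^1(F_n,V)^{\cor=0} = d\,(d_n-d_{n-1}) \dim V. \]
By theorem \ref{invert}, the source has the same dimension.
\end{proof}

By theorem \ref{frame}, the hypothesis holds for some $m$ as soon as $r \gg 0$. Proposition \ref{charframe} makes this uniform under twists.

\begin{coro}
If $V$ is given and $r \gg 0$, there is a constant $c$ such that the conclusion of theorem \ref{decomp} holds for $V(\delta)$, whenever $\delta : \Gamma \to \Qpbar^\times$ has level $m$ and $n \geq m+c$.
\end{coro}

\subsection{The $F$-analytic case}

Let $V$ be $F$-analytic and let $v$ be a basis of $\drig(V)$. For $k_0 \gg 0$, the family $\phiq^{-k_0}(v)$ is a basis of $\bfont_r^+ \otimes V$ consisting of locally $F$-analytic vectors, and hence a frame. If $f(T)$ converges on the circle $|T|=|u_k|$, then $\phiq^{-k}(f) = f(T_k) \in R_k^+$. Applying this to the entries of $\Mat(\phiq)^{\pm 1}$, we see that $\phiq^{-k}(v)$ is a basis of $N_k(V)$ for $k \gg 0$. By the definitions of $\psi$ and $\psiq$, we have $\psi \circ \phiq^{-k} = \phiq^{-(k-1)} \circ \psiq$.

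Since $\psiq$ enlarges annuli of convergence, the elements $y \in \drig(V)^{\psiq=1}$ are all defined on one annulus. For $n$ larger than a bound independent of $y$, we thus get $y_n = \phiq^{-n}(y) \in N_n(V)$, with $\psi(y_n)=y_{n-1}$.

\begin{theo}
\label{compare}
If $n \gg 0$, then for all $y \in \drig(V)^{\psiq=1}$ we have
\[ h^1_{F_n,V}(y) - q^{-1} \res\, h^1_{F_{n-1},V}(y) = \cl_{n,V}(y_n-y_{n-1}). \]
\end{theo}

\begin{proof}
Let $\gamma$ be the left hand side. It is killed by $\cor$, so that $\gamma = \sum_\tau \cl_{n,V^\tau}(x_\tau)$ by theorem \ref{decomp}. We first show that the terms with $\tau \neq 1$ vanish.

For such a $\tau$, the representation $\Cp \otimes V^\tau$ is trivial, so that $\nabla$ kills its $n$-analytic vectors. Hence $\nabla N_n(V^\tau)^{\psi=0} \subset t N_n(V^\tau)^{\psi=0}$, and this is an equality because the codimensions agree. The class $\gamma$ is that of an $F$-analytic extension, so its image in $\cH^1(F_n,\Cp \otimes V^\tau)$ is zero. By \eqref{cocycle}, we have $\ell(g) \theta(x_\tau) = (g-1)b$ for some $b \in \Cp \otimes V^\tau$. Then $b$ is $n$-analytic and $\theta(x_\tau) = \nabla b = 0$. Therefore $\cl_{n,V^\tau}(x_\tau)=0$.

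By proposition \ref{kernel}, it remains to compare the images of both sides under $\loc_1$. We use proposition 2.5.1 and theorem 2.5.8 of \cite{BF17}. They say that $h^1_{F_n,V}(y)$ is represented by $g \mapsto c(g)-(g-1)z$, where $z \in \widetilde{\bfont}^\dagger_{\mathrm{rig}} \otimes V$ and where $c : \Gamma_n \to \drig(V)^{\psiq=1}$ is a locally $F$-analytic cocycle with derivative
\[ c'(1) = q^{-n} \prod_{i=1}^d \frac{\ell(b_i) \nabla}{b_i-1}(y), \]
for a $\Zp$-basis $(b_i)$ of $\Gamma_n$. If $k \gg n$, then $\phiq^{-k}(z) \in \bfont_r^+ \otimes V$. Hence $\loc_1(h^1_{F_n,V}(y))$ is represented by the cocycle $\phiq^{-k} \circ c$, which has values in $N_k(V)$.

The class of such a cocycle is determined by its derivative in $(N_k(V)/\nabla)^{\Gamma_n}$ (proposition 2.1.3 of \cite{BF17}). By lemma \ref{psitrace}, $\psi^{k-n}$ identifies this space with $N_n(V)/\nabla$. On $N_n(V)$, each $\ell(b_i)\nabla/(b_i-1)$ is a convergent series in $\nabla$ with constant term $1$. The derivative is therefore $q^{-n} y_n$ modulo $\nabla$, so that $\loc_1(h^1_{F_n,V}(y))$ is given by the series \eqref{cocycle} with $y_n$ in place of $y$. Subtracting $q^{-1}$ times the same formula for $n-1$ finishes the proof.
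\end{proof}

\begin{rema}
\label{literal}
One cannot keep $\drig(V)^{\psiq=1}$ as the source for all overconvergent representations, if the maps are to be linear, continuous, $\Gamma_n$-invariant and functorial. Indeed, let $Y$ be the extension of $F$ by $F$ defined by $\tau \circ \ell$ with $\tau \neq 1$, and let $V$ be $F$-analytic with $V^{G_{F_n}}=0$. The subspace $\drig(V)^{\psiq=1}$ of $\drig(V \otimes Y)^{\psiq=1}$ is the image of the derivative of the action of $\Gamma_n$ in the direction $\tau$. It would therefore map to zero in $\cH^1(F_n,V \otimes Y)$. As $\cH^1(F_n,V)$ injects in that group, this would force $h^1_{F_n,V}=0$.
\end{rema}

\section{Explicit formulas for de Rham representations}

In this final chapter we prove theorems B, C and D. We assume that $V$ is de Rham at the identity, and we write $D = \ddr(V)$. The integer $h \geq 0$ is such that $\Fil^{-h} D = D$, that is, $t^h D \subset \bdr^+ \otimes V$.

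\subsection{Convergence of the periods}

For more general results on the convergence of de Rham periods, see \cite{GW26}.

\begin{prop}
\label{periods}
If $V$ has a frame of level $m$ and $n \geq m$, then $F_n \dpar{t} \otimes_{R_n^+} N_n(V) = F_n \dpar{t} \otimes D$. If $r \gg 0$, then $t^h D \subset N_n(V)$.
\end{prop}

\begin{proof}
The elements of $t^h D$ are $m$-analytic modulo each power of $t$. By lemma \ref{intrinsic}, their coordinates in the frame lie in $F_m \dcroc{t}$. The first claim follows by comparing dimensions.

Write $\Mat(\nabla) = \sum_i \Theta_i t^i$ with $\Theta_i$ a matrix over $F_m$. The $\Theta_i$ grow at most exponentially, by Taylor's formula and the bound on $\partial$. The eigenvalues of $\Theta_0$ are integers, because the frame spans a $\nabla$-stable lattice of $F_m \dpar{t} \otimes D$. If $\sum_i f_i t^i$ is the vector of coordinates of an element of $t^h D$, then
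\[ (i-h+\Theta_0) f_i = -\sum_{k=1}^i \Theta_k f_{i-k}. \]
By Cramer's rule and the inequality $|i!| \geq |p|^i$, the product of the $\max(1,\|(k-h+\Theta_0)^{-1}\|)$ over $k_0 \leq k \leq i$ grows at most exponentially in $i$, for a suitable $k_0$. Hence so do the $f_i$. By lemma \ref{shrink} and \eqref{normt}, the series $\sum f_i t^i$ converges in $\bfont_s^+$ for $s \gg 0$. Thus $t^h D \subset \bfont_r^+ \otimes V$ for $r \gg 0$, and lemma \ref{intrinsic} gives the second claim.
\end{proof}

In terms of $F_n \dpar{t} \otimes D$, we have $\nabla = t \cdot d/dt$, and $\psi$ acts by $q^{-1} \Tr_{F_n/F_{n-1}}$ on the coefficients.

\subsection{Exponentials and dual exponentials}

By Kato's theorem (\S II.1 of \cite{Kat93}, in the form of corollary 3.2.4 of \cite{BF17}), the image of a class $\gamma \in \cH^1(F_n,V)$ in $\cH^1(F_n,\bdr \otimes V)$ is represented by $g \mapsto \ell(g) x$ for a unique $x \in F_n \otimes D$. We put $\exp^*(\gamma)=x$. If $V$ is de Rham, this is the identity component of the dual exponential.

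\begin{theo}
\label{explicit}
Let $V$ have a frame of level $m$ and let $n \geq m+r$.
\begin{enumerate}
\item If $y \in N_n(V)^{\psi=0}$, then $\exp^*(\cl_{n,V}(y)) = q^{-n}[y]_0$.
\item If $h \geq 1$, and if $y \in N_n(V)[1/t]^{\psi=0}$ belongs to $F_n \dcroc{t} \otimes D$, then $\nabla_{h-1} \cdots \nabla_0\, y \in N_n(V)^{\psi=0}$ and
\[ \cl_{n,V}(\nabla_{h-1} \cdots \nabla_0\, y) = (-1)^{h-1}(h-1)! \exp_{F_n,V}(q^{-n}[y]_0). \]
\end{enumerate}
\end{theo}

\begin{proof}
For (1), write $y = [y]_0+\nabla y'$ with $y' \in F_n \dpar{t} \otimes D$. The cocycle \eqref{cocycle} is then equal to $q^{-n}(\ell(g)[y]_0+(g-1)y')$.

For (2), let $\omega = \nabla_{h-1} \cdots \nabla_1\, y$, which lies in $N_n(V)[1/t]^{\psi=0} \subset M_n(V)^{\psi=0}$. Since $\nabla_i$ kills $t^i$, we have
\[ \omega \equiv (-1)^{h-1}(h-1)!\, [y]_0 \bmod t^h F_n \dcroc{t} \otimes D, \]
and $t^h F_n \dcroc{t} \otimes D \subset \bdr^+ \otimes V$. This shows that $\nabla \omega$ has no pole, so that it lies in $N_n(V)^{\psi=0}$. It also shows that $\overline{\omega}$ is the principal part of $(-1)^{h-1}(h-1)!\,[y]_0$. The formula is now definition \ref{defcl}.
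\end{proof}

By proposition \ref{periods}, item (2) applies to all $y \in (R_n^+)^{\psi=0} \otimes D$ if $r \gg 0$. This proves theorem B.

\subsection{The big exponential map in $d$ variables}

Fix $r$ large enough for theorem \ref{frame} and proposition \ref{periods}, and a frame of $V$ of level $m_0$. Put $c = \max(m_0,c_0)+r$. Let $A$ be an affinoid algebra, let $\delta : \Gamma \to A^\times$ have level $m$, and take $n \geq m+c$. By proposition \ref{charframe}, $W = V \otimes A(\delta)$ has a frame of level $n-r$, and $N_n(W)$ contains $N_n(\delta) \otimes t^h D$. We let $\partial$ act on $N_n(\delta) \otimes D$ through the first factor. It is bijective on $N_n(\delta)^{\psi=0} \otimes D$ by theorem \ref{invert}.

\begin{defi}
For $f \in N_n(\delta)^{\psi=0} \otimes D$, we let $\Exp_{V,h}(f) = \cl_{n,W}(t^h \partial^h f)$.
\end{defi}

This map is $A[\Gamma]$-linear, since $t^h \partial^h = \prod_{i=0}^{h-1}(\nabla-w_1-i)$.

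\begin{theo}
\label{bigexp}
Let $x \in \mathrm{Sp}(A)$ be such that $j=w_1(x) \in \ZZ$. Then $V(\delta_x)$ is de Rham at the identity, and the map $\ev_x : f \mapsto q^{-n}[t^{-j} \partial^{-j} f_x]_0$ sends $N_n(\delta)^{\psi=0} \otimes D$ onto the kernel of $\Tr_{F_n/F_{n-1}}$ on $F_n \otimes \ddr(V(\delta_x))$. We have
\begin{align*}
\Exp_{V,h}(f)_x &= (-1)^{h+j-1} (h+j-1)! \exp_{F_n,V(\delta_x)}(\ev_x(f)) && \text{if $h+j \geq 1$,} \\
\exp^*(\Exp_{V,h}(f)_x) &= \ev_x(f)/(-h-j)! && \text{if $h+j \leq 0$.}
\end{align*}
\end{theo}

\begin{proof}
For $f \in N_n(\delta_x)$ we have $\nabla(t^{-j} f) = t \cdot t^{-j} \partial f$. The connection $t^{-1}\nabla$ therefore has no pole on the $F_n \dcroc{t}$-lattice spanned by $t^{-j} N_n(\delta_x)$, so this lattice has a horizontal basis. That basis is fixed by $\Gamma_n$. By Hilbert's theorem 90, $\delta_x$ is de Rham at the identity and the lattice is $F_n \dcroc{t} \otimes \ddr(\delta_x)$. In particular, $\Fil^{-h-j}$ is the whole of $\ddr(V(\delta_x))$. The claim about the image of $\ev_x$ follows by reducing modulo $t$, since $\partial$ is bijective.

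For $f \in N_n(\delta_x)^{\psi=0} \otimes D$, we now have $\frac{d}{dt}(t^{-j} f) = t^{-j} \partial f$ in $F_n \dcroc{t} \otimes \ddr(V(\delta_x))$. If $h+j \geq 1$, put $y = t^{-j} \partial^{-j} f$. Then
\[ \nabla_{h+j-1} \cdots \nabla_0\, y = t^{h+j} (d/dt)^{h+j} y = t^h \partial^h f, \]
and the first formula follows from (2) of theorem \ref{explicit}. If $h+j \leq 0$, Taylor's formula gives
\[ t^h \partial^h f = \sum_{i \geq 0} [t^{-j} \partial^{h+i} f]_0 \frac{t^{h+j+i}}{i!}. \]
The constant term is the one with $i=-h-j$, and the second formula follows from (1) of theorem \ref{explicit}.
\end{proof}

\begin{coro}
\label{family}
Let $\eta$ be a finite order character of conductor $n>c+e$, with values in a finite extension $E$ of $F$. Let $A$ be the ring of functions on $\eta \cdot \calW_{n-c}$ over $E$, with universal character $\delta$. There is an $A$-submodule of $\cH^1(F,V \otimes A(\delta))$ that specializes onto $\exp_{F,V(\delta_x)}(\ddr(V(\delta_x)))$ at every $x$ such that $h+w_1(x) \in \ZZ_{\geq 1}$.
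\end{coro}

\begin{proof}
The character $\eta^{-1}\delta$ has level $n-c$ and agrees with $\delta$ on $G_{F_n}$. Apply theorem \ref{bigexp} to it, view the resulting classes in $\cH^1(F_n,V \otimes A(\delta))$, and corestrict them to $F$. We have $\cor \circ \exp = \exp \circ \Tr$. Finally, the image of $\ev_x$ contains $\ddr(V(\delta_x))$ because $\eta$ is not trivial on $\Gamma_{n-1}$.
\end{proof}

\begin{rema}
If we allow $r$ to depend on $\delta$, the formulas become congruences of Kummer type. Choose $a_\tau \in F_\infty$ close to $\theta(t_\tau)$. By lemma \ref{shrink}, for $r \gg 0$ we can use $a_\tau$ instead of $t_{\tau,k}$ in the proof of proposition \ref{charframe}, and then $\beta=0$. Extend scalars to $\Cp$ and take $f = \varepsilon_b(T_n) v \otimes y$, with $b \in \OO_F^\times$, $y \in D$ and $n \gg 0$. At the characters $\delta_x = \prod_\tau (\tau \chilt)^{k_\tau}$, we get
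\[ \ev_x(f) = q^{-n}\, \varepsilon_b(u_n) \Big( \frac{\pi^n}{b \Omega t} \Big)^{k_1} \prod_{\tau \neq 1} \Big( \frac{a_\tau}{t_\tau} \Big)^{k_\tau} v_{\delta_x} \otimes y, \]
where $\Omega$ and the coefficients of $\varepsilon_b$ belong to the field of scalars.
\end{rema}

\subsection{The obstruction to a global map}

We prove theorem D by restricting to characters that come from $G_{\Qp}$, where the cyclotomic theory provides explicit classes. Every character $\rho$ of $G_{\Qp}$ is uniquely a product $\rho' \rho''$, where $\rho'$ factors through $\chicyc$ and $\rho''$ is unramified. We view $\rho'$ as a character of $\Zp^\times$.

Let $E/F$ be finite, let $\Lambda = \OO_E \dcroc{Z}$ and let $\rho : G_{\Qp} \to \Lambda^\times$ be a continuous character. The $\Lambda$-module $D'' = (W(\overline{\mathbf{F}}_p) \hot_{\Zp} \Lambda(\rho''))^{G_{\Qp}}$ is free of rank one, and $\phi$ acts on it by $\rho''(\mathrm{Frob})^{-1}$. If $\epsilon$ is a Dirichlet character of conductor $p^s$, let $G(\epsilon) = \sum_{u \in (\ZZ/p^s)^\times} \zeta_{p^s}^u \otimes \epsilon(u)$. In the next lemma, $\exp^*$ is the usual dual exponential over $\Qp$. The unramified twist is handled as in \cite{LZ14}.

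\begin{lemm}
\label{cyclo}
Let $b$ be a basis of $D''$ and let $a>1$ be an integer prime to $p$. There is a class $\mu \in \cH^1(\Qp,\Lambda(\rho))$ such that
\[ \exp^*(\mu_x) = \frac{a^j \epsilon(a)^{-1}-1}{j!\, p^{s(j+1)}} \cdot G(\epsilon)\, t_{\cyc}^j\, \phi^{-s}(b_x) \]
at every point $x$ where $\rho'_x = \chicyc^{-j} \epsilon$, with $j \geq 0$ and $\epsilon$ of conductor $p^s \geq p^2$.
\end{lemm}

\begin{proof}
Let $Y$ be the cyclotomic variable and let $f = (1+Y)^a-(1+Y)$. Since $f(0)=0$ and $\psi_p(f)=0$, the series $y = \sum_{i \geq 0} \phi^i(f \otimes b)$ converges in $\Zp \dcroc{Y} \hot_{\Zp} D''$ and satisfies $\psi_p(y)=y$. Fontaine's isomorphism (theorem II.1.3 of \cite{CC99}), applied to the finite quotients of $\Lambda(\rho'')$, attaches to $y$ a class $\mu_y$ in the cyclotomic Iwasawa cohomology of $\Lambda(\rho'')$. We take $\mu = \int_{\Zp^\times} \rho' \cdot \mu_y$.

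By theorem IV.2.1 of \cite{CC99}, the dual exponential of $\int_{1+p^s \Zp} \chicyc^{-j} \cdot \mu_{y_x}$ is the term in $t_{\cyc}^j$ of $p^{-s} \phi^{-s}(y_x)$. This is stated there for $s \gg 0$, and follows for all $s \geq 1$ by taking traces. The contribution of $f \otimes b$ to this term is
\[ \frac{a^j \zeta_{p^s}^a-\zeta_{p^s}}{j!\, p^{s(j+1)}}\, t_{\cyc}^j\, \phi^{-s}(b_x). \]
The other contributions have coefficients in $\Qp(\zeta_{p^{s-1}}) \otimes_{\Qp} D''_x[1/p]$, and disappear when we twist by $\epsilon$ and take the trace to $\Qp$.
\end{proof}

The neutral component $\calW_m^\circ$ of $\calW_m$ is smooth and geometrically connected, so that $A = \OO(\calW_m^\circ)$ is a domain. Let $\delta$ be its universal character.

\begin{theo}
\label{nogo}
Assume that $F \neq \Qp$ and that $m$ is large enough. Let $z \in \cH^1(F,A(\delta))$ be such that $z_x \in \exp_{F,\delta_x}(\ddr(\delta_x))$ for every locally algebraic $x$ of conductor $>m-2e$ whose weights are all large enough. Then $z$ is $A$-torsion.
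\end{theo}

\begin{proof}
We may extend scalars to a finite extension $E$ of $F$. The group $\Sigma$ is solvable and not trivial, so it has a nontrivial character $\nu = \nu' \nu''$.

We first construct a disk in $\calW_m^\circ$. The character $\Nm_{F/\Qp}(\chilt)$ is an unramified twist of $\chicyc$. Hence $\Tr_{F/\Qp} \circ \ell$ extends to a homomorphism $\lambda_0 : G_{\Qp} \to \Qp$ that is equal to $\log \chicyc$ on inertia. Let $\lambda$ be a multiple of $\lambda_0$ with image $\Zp$, let $\kappa = (1+Z)^\lambda$, and define $i$ by $\lambda(\Gamma_m) = p^i \Zp$. On the disk $\calC = \{ |Z| \leq |\zeta_{p^i}-1| \}$ we have $|(1+Z)^{p^i}-1| \leq |2p|$, so that $\kappa$ defines a map $\calC \to \calW_m^\circ$.

Let $\zeta$ be a root of unity of order $p^i$ or $p^{i-1}$, and let $k$ be a large and sufficiently divisible integer. There is a point $x(\zeta,k) \in \calC$ at which $\kappa = \zeta^\lambda \exp(k\lambda_0)$. On $G_F$, this character is $\zeta^\lambda \prod_\tau (\tau \chilt)^k$. Its conductor is $>m-2e$, because $\lambda(\Gamma_{m-2e}) = p^{i-2}\Zp$.

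We next pair with two explicit classes. Choose $a$ as in lemma \ref{cyclo} with $\nu'(a)=1$. Let $\mu$ be the class attached to $\rho = \chicyc \kappa^{-1}$ and a basis $b$. Let $\mu_\nu$ be the class attached to $\rho \nu$ and $b \otimes b_\nu$, where $b_\nu$ is a basis of the analogous $\OO_E$-module for $\nu''$. As $\nu$ is trivial on $G_F$, both classes restrict to $\cH^1(F,\OO(\calC)(\rho))$. Given $z' \in \cH^1(F,A(\delta))$, its cup products with them are two functions $\Phi, \Phi_\nu \in \cH^2(F,\OO(\calC)(1)) = \OO(\calC)$.

At $x=x(\zeta,k)$, lemma \ref{cyclo} applies with $j=k-1$ and $\epsilon = (\zeta^{-\lambda})'$, whose conductor $p^s$ tends to infinity with $m$. It shows that $\exp^*(\mu_x) \neq 0$, and that
\[ \exp^*(\mu_{\nu,x}) = G(\epsilon \nu') G(\epsilon)^{-1} \phi^{-s}(b_\nu) \cdot \exp^*(\mu_x). \]
The factor on the right is a unit of $F \otimes_{\Qp} E$ which does not depend on $k$. Let $J(\zeta) \in E^\times$ be its identity component. Suppose that $z'_x \in \exp(\ddr(\delta_x))$. Since $\exp$ and $\exp^*$ are adjoint, and $\ddr(\delta_x)$ is the identity component of the usual de Rham module, we get
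\begin{equation}
\label{ratio}
\Phi_\nu(x) = J(\zeta) \Phi(x), \qquad \text{and} \qquad \Phi(x) \neq 0 \text{ if } z'_x \neq 0.
\end{equation}

We claim that $J(\zeta)$ is not constant. Define $c_\epsilon \in (\ZZ/p^{\lfloor s/2 \rfloor})^\times$ by $\epsilon(1+y) = \zeta_{p^s}^{-c_\epsilon y}$ for $y \in p^{\lceil s/2 \rceil} \Zp$. If we group the terms of the Gauss sums of $\epsilon$ and $\epsilon \nu'$ by cosets of $1+p^{\lceil s/2 \rceil}\Zp$, only those with $u \equiv c_\epsilon$ survive. For large $m$, it follows that $J(\zeta)$ is a fixed nonzero multiple of $\nu'(c_\epsilon) \nu''(\mathrm{Frob})^s$. Let $\zeta_1$ have order $p^i$. If $\nu' \neq 1$, take $\zeta_2 = \zeta_1^u$ with $\nu'(u) \neq 1$, which multiplies $c_\epsilon$ by $u$ and preserves $s$. If $\nu'=1$, take $\zeta_2 = \zeta_1^p$, which lowers $s$ by one. In both cases $J(\zeta_1) \neq J(\zeta_2)$.

Fix $k$ and put $x_l = x(\zeta_l,k)$ for $l=1,2$. Suppose that $z'$ satisfies the hypothesis of the theorem in neighborhoods of $x_1$ and $x_2$. By \eqref{ratio}, each function $\Phi_\nu-J(\zeta_l)\Phi$ has infinitely many zeroes on the affinoid disk $\calC$, and so is zero. Therefore $\Phi=0$, and \eqref{ratio} gives $z'_{x_1}=0$.

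Finally, assume that $z$ is not torsion. We construct a $z'$ as above with $z'_{x_1} \neq 0$. By \S 1 of \cite{Pot13}, the cohomology of $A(\delta)$ is computed by a perfect complex, compatibly with base change. Let $H = \cH^1(F,A(\delta))$, and let $\OO_l$ be the analytic local ring at $x_l$, which is a domain and is flat over $A$. The groups $\cH^0$ and $\cH^2$ vanish at $x_l$, so that $H$ is free near $x_l$, with fibers $\cH^1(F,\delta_x)$.

The exponential is injective on the line $\ddr(\delta_{x_l})$, since $\delta_{x_l}$ has positive weights and is not crystalline. Corollary \ref{family}, with $V=F$ and $h=0$, thus provides $\omega_l \in H \otimes_A \OO_l$ that is part of a basis and spans $\exp(\ddr(\delta_x))$ at the nearby locally algebraic points with positive weights. Those with large weights are Zariski dense in each small polydisk around $x_l$, so that $z \in \OO_l \omega_l$.

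Let $L \subset H$ be the preimage of the torsion submodule of $H/Az$. It has rank one, and $H/L$ embeds in a free $A$-module. Hence $L \otimes_A \OO_l$ is a saturated submodule of rank one of $H \otimes_A \OO_l$ that contains $z \neq 0$, and so it is equal to $\OO_l \omega_l$. Every $z' \in L$ therefore satisfies the hypothesis near $x_1$ and $x_2$, and some $z' \in L$ has $z'_{x_1} \neq 0$. This is a contradiction.
\end{proof}

\end{document}
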